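\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\db}{\bar\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\mathbf e}
\newcommand{\n}{\mathbf n}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[One-sided decoupling and $L^p$ estimates for $\db$]
{One-sided decoupling and sharp $L^p$ estimates for $\db$ on Lie balls
and tube domains over Lorentz cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge3$ and $p>1$. We show that the equation $\db u=f$ for $(0,1)$-forms is
solvable in $L^p$ on the Lie ball of $\C^n$ if and only if $p<4+\frac4{n-2}$,
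and that it has a bounded linear solution operator if and only if
$p<3+\frac4{n-2}$. The main tool is a one-sided decoupling theorem for the
paraboloid, which holds up to $p=\infty$.
\end{abstract}
\maketitle

\section{Introduction}

Let $n\ge3$ and $m=n-2$. Writing $y=(y_1,y',y_n)\in\R\times\R^m\times\R$, we
realize the Lorentz cone and its determinant as
$$\Omega=\{y:\ y_n>0,\ \Delta(y)>0\},\qquad \Delta(y)=y_1y_n-|y'|^2 .$$
The tube domain $\D=\R^n+i\Omega$ is biholomorphic to the Lie ball, or Cartan
domain of type IV,
$$\LL=\{z\in\C^n:\ |z|<1,\ h(z)>0\},\qquad h(z)=1-2|z|^2+|z\cdot z|^2 .$$
For $\alpha\ge0$ we put $\nu=\alpha+\frac n2$ and
$$L^p_\alpha(\LL)=L^p(\LL,h^\alpha dV),\qquad
L^p_\alpha(\D)=L^p(\D,\Delta^{\alpha}(y)\,dx\,dy).$$
Both norms are written $\|\cdot\|_{p,\alpha}$. If $f$ is a $(0,1)$-form, $|f|_B$
is its length in the Bergman metric and $\|f\|_B=\|\,|f|_B\|_{p,\alpha}$.

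Our question is the following. For which $p$ is every $\db$-closed $(0,1)$-form
with coefficients in $L^p_\alpha(\LL)$ equal to $\db u$ for some
$u\in L^p_\alpha(\LL)$?

Without weight, the case $p=2$ is H\"ormander's theorem. All exponents are
allowed on strongly pseudoconvex domains \cite{Ke}, and all $1<p<\infty$ on
smoothly bounded convex domains of $\C^2$ \cite{Po}. Uniform estimates hold on
convex domains of finite type \cite{DFF} and on polydiscs \cite{DPZ,Li,Yu}.
Pseudoconvex counterexamples are given in \cite{Si,Du}. The boundary of $\LL$
has both corners and analytic discs, and it is not a product. The problem of
uniform estimates on the Cartan domains was raised by Henkin and Leiterer and by
Sergeev; see Dong, Li and Treuer \cite{DLT}. The latter paper, which is the
closest to ours, gives sharp pointwise bounds for the canonical solution, and
bounded solutions under stronger hypotheses on $f$. To our knowledge, the set of
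admissible $p$ has not been found for any irreducible domain of rank at least two.

The corresponding problem for the Bergman projection of $\D$ was reduced to a
decoupling inequality in \cite{BBGR}, and is settled by the next theorem (see
\cite{BGN}). For $\xi=(\xi',\xi_{m+1})\in\R^{m+1}$ let
$q(\xi)=\xi_{m+1}-|\xi'|^2$. Given $0<\delta\le1\le A$, a
\emph{$(\delta,A)$-family} is a family $F=(F_a)$ of functions on $\R^{m+1}$,
indexed by a $\delta$-separated subset of $\{a\in\R^m:|a|\le A\}$, such that the
spectrum of $F_a$ lies in
$$\{|\xi'-a|\le A\delta,\ |q(\xi)|\le A\delta^2\}.$$
We set $[F]_p=(\sum_a\|F_a\|_p^2)^{1/2}$.

\begin{theorem}[Bourgain--Demeter \cite{BD}]\label{BD}
For $2\le p<\infty$ and $\eps>0$, every $(\delta,A)$-family satisfies
$$\Big\|\sum F_a\Big\|_p\le C_{m,p,\eps,A}\,\delta^{-\eps}
\big(1+\delta^{\frac{m+2}p-\frac m2}\big)[F]_p .$$
\end{theorem}

The loss for $p>2+4/m$ is unavoidable. We prove that it disappears, even for
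$p=\infty$, if one may subtract from $\sum F_a$ a function with spectrum strictly
on one side of the paraboloid (Theorem \ref{onesided}). The $\db$-equation offers
exactly this freedom, since functions with spectrum inside the cone extend
holomorphically. We deduce that, for $1<p\le\infty$,
\begin{itemize}
\item $\db$ is solvable in $L^p_\alpha(\LL)$ if and only if
$p<4+\frac{4\alpha+4}{n-2}$ (Theorem \ref{main});
\item it is solvable by a bounded linear operator if and only if
$p<3+\frac{2\alpha+4}{n-2}$ (Theorem \ref{linear}).
\end{itemize}
The second number is the critical exponent of the Bergman projection. Between
the two exponents, solutions with estimates exist, but no linear formula provides
them. The case $p=\infty$ answers the question on uniform estimates negatively
for type IV. The other Cartan domains are not treated here.

Our scheme has a parallel in the work of Nana and Sehba on Carleson embeddings
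\cite{NS}. They pass to atoms indexed by a lattice, with coefficients in a
weighted $l^p$ space, and, following Luecking, they use Khinchine's inequality to
give a sum of atoms the size of its square function. Here the signs of the atoms
are imposed by $f$ and cannot be randomized. We reach the same size by a
holomorphic correction, and this works beyond the range where the Bergman
projection is bounded.

Several other ideas are borrowed. We use the splitting into transversal and
coplanar directions of \cite{BG,BD}, Guth's directed volumes of a bisecting
hypersurface \cite{Gu}, analytic cut-off functions as in the interpolation of
Hardy spaces \cite{Ki}, and the approximation of a thin slice of a cone by a
cylinder \cite{PS}. For plane curves, one-sided phenomena of this kind go back to
Yudin and Fournier; see \cite{Fo}.

Section 2 collects the tools. Section 3 contains the one-sided decoupling
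theorem. In Section 4 we give an atomic decomposition modulo holomorphic
functions and prove the two characterizations.

We write $X\lesssim Y$ for $X\le CY$, and $X\simeq Y$ for a two-sided bound.
The positive constants $C,c$ may change at each occurrence and depend on the
fixed parameters $n,p,\alpha,A,\gamma,\eps$.

\section{Preliminary results}

\subsection{The Lorentz cone and the Bergman metric}
We parametrize $\Omega$ by
$$y=Y(t,v,s)=(t+s|v|^2,\,-sv,\,s),\qquad t,s>0,\ v\in\R^m .$$
The letters $t,v,s$ denote the coordinates of $y=\operatorname{Im}z$, and
$t_w,v_w,s_w$ those of a second point $w\in\Omega$. We have $\Delta(y)=ts$,
$|y|\simeq t+s|v|^2+s$ and $dy=s^m\,dt\,dv\,ds$. The invariant measure is
$$d\mu=\Delta^{-n/2}dy=d\mu_s\,\frac{ds}s,\qquad
d\mu_s=(s/t)^{m/2}dv\,\frac{dt}t,$$
so that $\Delta^\alpha dy=\Delta^\nu d\mu$. The formula
$$g_yY(t_1,v_1,s_1)=Y\big(tt_1,\ v+\sqrt{t/s}\,v_1,\ ss_1\big)$$
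defines a group of linear automorphisms of $\Omega$, with $g_y\e=y$ for
$\e=(1,0,1)$. The fields $t\partial_t$, $\sqrt{t/s}\,\partial_{v_j}$,
$s\partial_s$ are invariant under this group, so they have constant Bergman length.

Fourier transforms in $x$ refer to the pairing
$(\xi|x)=\xi_1x_1+2\xi'\cdot x'+\xi_nx_n$. For $\xi_1>0$ put $a(\xi)=\xi'/\xi_1$
and $\varrho(\xi)=\xi_n-|\xi'|^2/\xi_1$. Then
\begin{equation}\label{pair}
(\xi|y)=t\xi_1+s\xi_1|v-a|^2+s\varrho,
\end{equation}
and the adjoint $g_y^*$ acts by
$(\xi_1,a,\varrho)\mapsto(t\xi_1,\sqrt{s/t}\,(a-v),s\varrho)$.
Composition with $g_y^*$ does not change the norm of a Fourier multiplier.

The Cayley transform $\Phi:\D\to\LL$ satisfies
$$h(\Phi(z))=C\Delta(y)|\Delta(z+i\e)|^{-2},\qquad
|\det\Phi'(z)|=C|\Delta(z+i\e)|^{-n},$$
and the entries of $\Phi'(z)^{-1}$ are quadratic polynomials
\cite[Chapter X]{FK}. Pull back by $\Phi$ and multiply by
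$\Delta((z+i\e)/i)^{-2(\alpha+n)/p}$. This operation commutes with $\db$, and
preserves $\|u\|_{p,\alpha}$ and $\|f\|_B$ up to a constant factor. Statements
about these two norms are therefore the same on $\D$ and on $\LL$.

In the rest of this section, $1<p<\infty$.

\begin{lemma}\label{dense}
The forms $\db u$, $u\in C_c^\infty$, are dense among the $\db$-closed forms with
$\|f\|_B<\infty$.
\end{lemma}
\begin{proof}
We work on the convex domain $\LL$, where $f=\db u$ for some
$u\in L^p_{\rm loc}$. Let $u_r,f_r$ be the pull-backs by $z\mapsto rz$,
$\frac12\le r<1$. By homogeneity the Bergman metric is comparable to the
Kobayashi metric, so $|f_r|_B(z)\lesssim|f|_B(rz)$. Also $h(z)\le h(rz)$. The
pull-backs are thus uniformly bounded for $\|\cdot\|_B$. They converge to the
identity on continuous forms with compact support, hence $f_r\to f$. Now
$u_r\in L^p_\alpha$. Since the metric is complete, there are compactly supported
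cut-offs tending to $1$ whose gradients tend to $0$ uniformly. Multiply $u_r$ by
them and mollify.
\end{proof}

\subsection{Some integral estimates}
Let $\kappa(y)=\exp(-c(t+s|v|^2+s+1/s))$, with any $c>0$.

\begin{lemma}\label{schur}
The operator $\varphi\mapsto\int\kappa(g_w^{-1}y)\varphi(w)\,d\mu(w)$ is bounded
on $L^p(\Delta^\nu d\mu)$. The same holds on each level $\{s={\rm const}\}$ with
$\mu_s$ in place of $\mu$, uniformly in $s$. If the sets $g_{y_\theta}\mathcal U$
have bounded overlap for a compact neighborhood $\mathcal U$ of $\e$, then
$$\int\Big|\sum_\theta c_\theta\,\kappa(g_{y_\theta}^{-1}y)\Big|^p\Delta^\nu d\mu
\lesssim\sum_\theta|c_\theta|^p\Delta^\nu(y_\theta).$$
\end{lemma}
\begin{proof}
We have
$$\kappa(g_w^{-1}y)=\exp\Big(-c\Big(\frac t{t_w}+\frac{s|v-v_w|^2}{t_w}
+\frac s{s_w}+\frac{s_w}s\Big)\Big).$$
Integrating the Gaussian first, we find for $0<\eps<\nu-\frac m2$ that
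$$\int\kappa(g_w^{-1}y)\,t_w^{-\eps}d\mu(w)=Ct^{-\eps},\qquad
\int\kappa(g_w^{-1}y)\,t^{-\eps}\Delta^\nu(y)\,d\mu(y)=Ct_w^{-\eps}\Delta^\nu(w),$$
and likewise on a level. Schur's test gives the first two assertions. The third
follows from the first with
$\varphi=\sum|c_\theta|\one_{g_{y_\theta}\mathcal U}$ and a smaller $c$.
\end{proof}

For $\xi$ in a compact subset of $\Omega$ we have $(\xi|y)\ge c|y|$ for all
$y\in\Omega$. So $e^{-(\xi|y)}$, times a cut-off in $C_c^\infty(\Omega)$, is a
multiplier of norm $O(e^{-c|y|})$. Translating in $\xi_n$, we obtain two facts.
\begin{itemize}
\item[(M1)] If $F$ has spectrum in a fixed compact subset of
$\{\xi_1>0,\ \varrho>-b\}$, its entire extension satisfies
$\|F(\cdot+iy)\|_p\lesssim e^{bs-c|y|}\|F\|_p$.
\item[(M2)] On functions with spectrum in $\{1\le\xi_1\le2,\ |a|\le1\}$, the
multiplier $e^{-\xi_1(y_1-1)-2\xi'\cdot y'}$ has norm $O(e^{3s-c|y|})$.
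\end{itemize}

Fixing $z_n$ in $\D$ gives the fibre $\D_s=\{(z_1,z'):y_1>|y'|^2/s\}$. By
invariance, the Bergman length in $\D_s$ of the restriction of a form is at most
a constant times its length in $\D$. The next estimate is classical (compare
\cite{Ch}).

\begin{lemma}\label{fibre}
For $u\in C_c^\infty(\D_s)$ there is a holomorphic $H$ on $\D_s$ with
$\int|u-H|^pt^\alpha dV\lesssim\int|\db u|_B^p\,t^\alpha dV$, uniformly in $s$.
\end{lemma}
\begin{proof}
By dilation we may take $s=1$. The substitution
$z_1\mapsto z_1+\frac i2z'\cdot z'$ maps $\D_1$ onto a Siegel half-space. So it
suffices to treat the unit ball of $\C^{n-1}$, with the probability measure
$dv_\alpha=c(1-|z|^2)^\alpha dV$.

If $M(r)$ is the spherical mean of a function $U$, then $rM'(r)$ is the mean of
$2\sum\bar\zeta_j\partial U/\partial\bar\zeta_j$. Hence
$$\Big|U(0)-\int U\,dv_\alpha\Big|\lesssim
\int|\db U|_B\,|\zeta|^{3-2n}dv_\alpha(\zeta).$$
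Let $\varphi_z$ be the involution exchanging $0$ and $z$, and take
$U=(u\circ\varphi_z)(1-\langle\cdot,z\rangle)^{-n-\alpha}$. If $H$ is the
weighted Bergman projection of $u$, we get
$$|u(z)-H(z)|\lesssim\int\frac{|\db u|_B(\zeta)\,|\varphi_z(\zeta)|^{3-2n}}
{|1-\langle z,\zeta\rangle|^{n+\alpha}}\,dv_\alpha(\zeta).$$
The region $|\varphi_z|<\frac12$ gives an invariant convolution with a compactly
supported integrable kernel. The rest is bounded on $L^p(dv_\alpha)$ by the
Forelli--Rudin theorem \cite[Theorem 2.10]{Zhu}.
\end{proof}

\subsection{A lemma on families of cubes}
The following is a form of an argument of Guth \cite{Gu}.

\begin{lemma}\label{cubes}
Let $\mathcal E$ be a finite set of cubes of a grid in $\R^d$. There are unit
vectors $\n_Q$, $Q\in\mathcal E$, such that for every line $\ell$ with unit
direction $\omega$,
$$\sum_{4Q\cap\ell\ne\emptyset}|\n_Q\cdot\omega|\le C_d(\#\mathcal E)^{1/d}.$$
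\end{lemma}
\begin{proof}
Assume the cubes have side $1$. The polynomial ham sandwich theorem gives a
polynomial $P\ne0$ of degree $D\lesssim(\#\mathcal E)^{1/d}$ such that
$\phi=\operatorname{sgn}P$ has mean zero on each $Q$. Let $V_Q(\omega)$ be the
total variation of the measure $\partial_\omega\phi$ on the interior of $Q$. On
almost every line parallel to $\ell$, $\phi$ has at most $D$ jumps. Fubini's
theorem in a cylinder around $\ell$ gives
$\sum_{4Q\cap\ell\ne\emptyset}V_Q(\omega)\lesssim D$.

Now $V_Q$ is a seminorm, and $1=\int_Q|\phi|\lesssim\max_{|\omega|=1}V_Q(\omega)$
by Poincar\'e's inequality. By the Hahn--Banach theorem there is a unit vector
$\n_Q$ with $|\n_Q\cdot\omega|\lesssim V_Q(\omega)$ for all $\omega$.
\end{proof}

\section{One-sided decoupling for the paraboloid}

In this section $m\ge0$ is arbitrary and $d=m+1$. A function is \emph{$r$-deep}
if its spectrum lies in $\{q\ge r\}$. For $\gamma>0$, consider the statement
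\begin{itemize}
\item[$\mathrm D_m(\gamma)$:] for every $A$ there is $C$ such that, for all
$\delta$ and all $(\delta,A)$-families in $L^2$, one can write $\sum F_a=G+H$,
where $H$ is $\delta^2$-deep and
$$\|G\|_2\le C[F]_2,\qquad\|G\|_\infty\le C\delta^{-\gamma}[F]_\infty .$$
\end{itemize}
Taking $H=0$ shows that it holds for $\gamma\ge m/2$.

\subsection{Four reductions}
Assume $\mathrm D_m(\gamma)$.

(R1) \emph{Depth and spectrum.} For any fixed $D$ we may take $H$ to be
$D\delta^2$-deep: apply the statement to $e^{-iD\delta^2x_d}F_a$. We may also
take the spectra of $G$ and $H$ in a fixed ball: apply a smooth multiplier equal
to $1$ on the spectra of the $F_a$.

(R2) \emph{Rescaling.} Let $\delta\le\sigma\le1$, and assign each $a$ to a
nearest $b\in\sigma\Z^m$. The affine map
$$\xi\mapsto\big((\xi'-b)/\sigma,\ (\xi_d-2b\cdot\xi'+|b|^2)/\sigma^2\big)$$
divides $q$ by $\sigma^2$. So there is a $(\sigma,C)$-family $(G_b)$ such that
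each $G_b-\sum_{a\to b}F_a$ is $D\delta^2$-deep and
$$[G]_2\lesssim[F]_2,\qquad[G]_\infty\lesssim(\sigma/\delta)^\gamma[F]_\infty .$$

(R3) \emph{An extra variable.} Let the $F_a$ also depend on $x''\in\R$, with
frequencies in an interval $I$ in that variable. Then the statement remains true,
with these frequencies of $G,H$ in $2I$. Indeed, normalize $I=[-1,1]$. By
sampling,
$$F_a(x,x'')=\sum_{j\in\Z}F_a(x,j)\beta(x''-j),\qquad
\sum_j\|F_a(\cdot,j)\|_2^2\lesssim\|F_a\|_2^2,$$
where $\beta$ is a Schwartz function with spectrum in $2I$. Apply the statement
for each $j$.

(R4) \emph{Localization.} Fix a real Schwartz function $\eta$ with spectrum in
the unit ball and $\int\eta^2=1$. For $R\ge1$ and $k\in\Z^d$ let
$\eta_k(x)=\eta(x/R-k)$. By Poisson's formula, $\sum\eta_k^2=1$. Suppose that
$\eta_kf=G_k+H_k$, where $f\in L^2$ and the $H_k$ are $r$-deep with spectra in a
fixed ball. Then $f=G+H$ with $G=\sum\eta_kG_k$, the function $H$ is
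$(r-C/R)$-deep, and
$$\|G\|_2^2\le\sum\|G_k\|_2^2,\qquad\|G\|_\infty\lesssim\sup\|G_k\|_\infty .$$

\begin{lemma}\label{narrow}
Assume $\mathrm D_m(\gamma)$ and $\mathrm D_{m-1}(\gamma/2)$. Let
$\sigma\le\tau\le1$, and let $F$ be a $(\sigma,A)$-family in $L^2$ whose indices
lie within $A\tau$ of an affine hyperplane of $\R^m$. Then $\sum F_a=G+H$, where
$H$ is $\sigma^2$-deep and
$$\|G\|_2\lesssim[F]_2,\qquad
\|G\|_\infty\lesssim\sigma^{-\gamma}\tau^{\gamma/2}[F]_\infty .$$
\end{lemma}
\begin{proof}
After an affine map preserving $q$, the hyperplane is $\{a_m=0\}$. Use (R2) to
pass to a $(\tau,C)$-family, at the cost $(\tau/\sigma)^\gamma$ in $L^\infty$.
All spectra then lie in $\{|\xi_m|\le C\tau\}$. Add up the boundedly many terms
whose indices have the same first $m-1$ coordinates. The result is a
$(\tau,C)$-family in one dimension less, with $x_m$ as an extra variable. Apply
(R3) and (R1) to $\mathrm D_{m-1}(\gamma/2)$, at the cost $\tau^{-\gamma/2}$. On
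the spectrum of the correction, $q\ge D\tau^2-\xi_m^2\ge\tau^2$ if $D$ is large.
\end{proof}

\subsection{The decoupling theorem}

\begin{theorem}\label{onesided}
The statement $\mathrm D_m(\gamma)$ holds for all $m\ge0$ and $\gamma>0$.
\end{theorem}
\begin{proof}
The case $m=0$ is trivial. Assume the theorem for $m-1$, and assume
$\mathrm D_m(\gamma)$ for some $0<\gamma\le m/2$. Put
$J=\lceil20d/\gamma\rceil$. We shall prove $\mathrm D_m(\gamma-\gamma^2/(8dJ))$.
This lowers $\gamma$ by at least $\gamma^3/(168d^2)$, so the theorem follows by
iteration from $\gamma=m/2$.

The idea is that the two bounds in $\mathrm D_m(\gamma)$ confine the large values
to a sparse set. On that set, deep corrections remove all directions except those
close to a hyperplane.

We may suppose that $\delta$ is small. Let
$$L=\lfloor\delta^{-1/J}\rfloor,\qquad\sigma=L^{-3},\qquad
\tau=L^{-\gamma/(4d)},\qquad B=(\sigma/\delta)^\gamma\ge L^{(J-3)\gamma}.$$
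By (R4) with $R=L^{2J+1}$, it is enough to consider a family with
$[F]_\infty\le1$ and $[F]_2^2\le L^{(2J+1)d}$, and to write $\sum F_a=G+H$ with
\begin{equation}\label{goal}
H\ \text{$2\delta^2$-deep},\qquad\|G\|_2\lesssim[F]_2,\qquad
\|G\|_\infty\lesssim\delta^{-\gamma}\tau^{\gamma/2}.
\end{equation}
By (R2) there is a $(\sigma,C)$-family $(G_b)$ with $[G]_\infty\lesssim B$ and
$[G]_2\lesssim[F]_2$, such that $\sum F_a-\sum G_b$ is $2\delta^2$-deep. Each
$G_b$ has spectrum in $\{q\ge-A\delta^2\}$.

\emph{Step 1: the large values are sparse.} Let $\mathcal Q_j$ be the standard
grid of side $L^j$. Call $Q\in\mathcal Q_8$ \emph{heavy} if
$\sup_{2Q}|G_b|>\sigma^mB$ for some $b$, and let $E$ be the union of the heavy
cubes. Since the spectra are bounded,
$\sum_{Q\in\mathcal Q_8}\sup_{2Q}|G_b|^2\lesssim\|G_b\|_2^2$. Hence
$$|E|\lesssim L^{8d}\sigma^{-2m}B^{-2}L^{(2J+1)d}.$$
The density of $E$ in any cube of $\mathcal Q_{2J-1}$ is therefore at most
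$CL^{10d+6m+6\gamma-2J\gamma}\le L^{-J\gamma}$.

For $8\le j\le2J-2$, let $\mathcal E_j$ be the set of cubes of $\mathcal Q_j$ in
which the density of $E$ exceeds $L^{\gamma/2}$ times its density in the parent
cube of $\mathcal Q_{j+1}$. A parent contains at most $L^{d-\gamma/2}$ of them.
Every heavy cube lies in a cube of some $\mathcal E_j$, since otherwise
$1\le L^{(2J-9)\gamma/2}L^{-J\gamma}<1$.

Apply Lemma \ref{cubes} to the cubes of $\mathcal E_j$ inside each parent, and
note that $(L^{d-\gamma/2})^{1/d}=\tau^2L$. Let $\omega_b$ be the unit vector
in the direction of $(-2b,1)$, and set
$$\mathcal E_j(b)=\{Q\in\mathcal E_j:\ |\n_Q\cdot\omega_b|\ge\tau\}.$$
A line parallel to $\omega_b$ meets $4Q$ for at most $C\tau L$ cubes
$Q\in\mathcal E_j(b)$ with a given parent.

\emph{Step 2: one-sided cut-off functions.} Fix $b,j$ and write
$\omega=\omega_b$. Take $\phi\in C_c^\infty$ with $0\le\phi\le1$, equal to $1$ on
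the cubes $3Q$ and supported in the union of the $4Q$, $Q\in\mathcal E_j(b)$. By
Step 1, its mean on any segment of length $L^{j+1}$ parallel to $\omega$ is
$O(\tau)$. Let $\vartheta\in C_c^\infty(\R)$ be real, even and equal to $1$ on
$[-1,1]$. Define $W$ by
$$\widehat W(\zeta)=2\cdot\one_{\{\zeta\cdot\omega>0\}}
\big(1-\vartheta(L^{j+1}\zeta\cdot\omega)\big)\widehat\phi(\zeta).$$
Then $\phi-\operatorname{Re}W$ is the convolution of $\phi$ along $\omega$ with a
Schwartz function at scale $L^{j+1}$, so $\operatorname{Re}W\ge\phi-C\tau$. Thus
$$|e^{-W/\tau}|\le Ce^{-\phi/\tau}.$$
As $\widehat W\in L^1$, the exponential series shows that $e^{-W/\tau}-1$ has
spectrum in $\{\zeta\cdot\omega\ge L^{-j-1}\}$.

Fix a Schwartz function of integral $1$ with spectrum in the unit ball. Let
$\Psi_{b,j}$ be the convolution of $e^{-W/\tau}$ with its $L^1$-normalized dilate
at scale $L^{j-1}$, and let $\Psi_b=\prod_j\Psi_{b,j}$. By rapid decay,
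\begin{equation}\label{small}
\|\Psi_b\|_\infty\lesssim1,\qquad
|\Psi_b|\lesssim\sigma^m\ \text{ on $2Q$ for }Q\in\textstyle\bigcup_j\mathcal E_j(b).
\end{equation}
The spectrum of $\Psi_{b,j}-1$ lies in
$\{\zeta\cdot\omega\ge L^{-j-1},\ |\zeta|\le L^{1-j}\}$. Hence on the spectrum of
$\Psi_b-1$,
$$\zeta\cdot\omega\ge\max(L^{-2}|\zeta|,\,L^{1-2J}),\qquad|\zeta|\le2L^{-7}.$$
For such $\zeta$, and for $\xi$ in the spectrum of $G_b$,
\begin{align*}
q(\xi+\zeta)-q(\xi)&=\zeta\cdot(-2b,1)-2(\xi'-b)\cdot\zeta'-|\zeta'|^2\\
&\ge\zeta\cdot\omega-C\sigma|\zeta|\ \ge\ \tfrac12\zeta\cdot\omega\ \ge\ \tfrac12L\delta^2 .
\end{align*}
So $(\Psi_b-1)G_b$ is $2\delta^2$-deep, and $(\Psi_bG_b)$ is a
$(\sigma,C)$-family. It remains to decompose $\sum\Psi_bG_b$ as in \eqref{goal}.

\emph{Step 3: the remaining directions.} We use (R4) with $R=L^7$. For each $k$,
the functions $F^k_b=\eta_k\Psi_bG_b$ form a $(\sigma,C)$-family, and
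$$[F^k]_\infty\lesssim B,\qquad\sum_k[F^k]_2^2\lesssim[F]_2^2 .$$
Let $Q_0\in\mathcal Q_8$ contain $Rk$. Outside $2Q_0$ we have
$|\eta_k|\lesssim\sigma^m$. If $Q_0$ is not heavy, put $N_k=\emptyset$. Otherwise
choose $Q\in\bigcup\mathcal E_j$ containing $Q_0$, and put
$N_k=\{b:|\n_Q\cdot\omega_b|<\tau\}$. In both cases, by \eqref{small},
$$\|F^k_b\|_\infty\lesssim\sigma^mB\qquad(b\notin N_k).$$
The sum of these $O(\sigma^{-m})$ terms is $O(B)$ in $L^\infty$. It is
$O([F^k]_2)$ in $L^2$, since their spectra have bounded overlap.

Write $\n_Q=(\n',\n_d)$. For $b\in N_k$ we have
$|\n_d-2\n'\cdot b|\lesssim\tau$. If such a $b$ exists, then $|\n'|\gtrsim1$, so
$N_k$ lies within $C\tau$ of a hyperplane. Apply Lemma \ref{narrow} to
$(F^k_b)_{b\in N_k}$. Altogether $\sum_bF^k_b=G^k+H^k$, where $H^k$ is
$\sigma^2$-deep, $\|G^k\|_2\lesssim[F^k]_2$, and
$$\|G^k\|_\infty\lesssim B+\sigma^{-\gamma}\tau^{\gamma/2}B
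\lesssim\delta^{-\gamma}\tau^{\gamma/2}.$$
As in (R1), we may take the spectra in a fixed ball. Since
$\sigma^2-C/R\ge2\delta^2$, (R4) gives \eqref{goal}.
\end{proof}

\begin{corollary}\label{lp}
Let $1<p<\infty$ and $\eps>0$. For every $(\delta,A)$-family in $L^p$ one can
write $\sum F_a=G+H$, where $H$ is $\delta^2$-deep and
$$\|G\|_p^p\lesssim\delta^{-m(\frac p2-1)_+-\eps}\sum_a\|F_a\|_p^p .$$
The refinements {\rm(R1)} and {\rm(R3)} hold here too.
\end{corollary}
\begin{proof}
Let $T_a$ be a smooth multiplier equal to $1$ on the set that contains the
spectrum of $F_a$, and supported in a set of the same form with a larger $A$. By
rescaling, we can take kernels that are uniformly bounded in $L^1$. For $p\le2$
take $H=0$: the map $(F_a)\mapsto\sum T_aF_a$ is bounded from $l^p(L^p)$ to $L^p$
for $p=1,2$, hence in between.

Let $p>2$. For $k\in\Z$ put $E_{a,k}=\{2^{k-1}<|F_a|\le2^k\}$, and apply Theorem
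\ref{onesided} to the family $T_a(F_a\one_{E_{a,k}})$. With
$M=C\delta^{-m/2-\gamma}$, we obtain $G_k$ such that
$$\|G_k\|_\infty\le M2^k,\qquad\|G_k\|_2^2\lesssim4^k\sum_a|E_{a,k}| .$$
For numbers $0\le c_k\le1$ one has
$(\sum2^kc_k)^p\lesssim S:=\sum2^{kp}c_k^2$. To see this, use $c_k\le1$ when
$2^{kp}\le S$ and $c_k\le S^{1/2}2^{-kp/2}$ otherwise. Taking
$c_k=|G_k|/(M2^k)$ gives
$$\Big\|\sum|G_k|\Big\|_p^p\lesssim M^{p-2}\sum_{a,k}2^{kp}|E_{a,k}|
\lesssim M^{p-2}\sum_a\|F_a\|_p^p .$$
Let $G=\sum G_k$ and $\gamma=\eps/(p-2)$. The proofs of (R1) and (R3) are unchanged.
\end{proof}

\section{$L^p$ estimates for $\db$ and linear solution operators}

Again $m=n-2$. We write $u\equiv u'$ when $u-u'$ is holomorphic on $\D$.
Functions with compact spectrum are identified with their entire extensions.

\subsection{Atomic decomposition modulo holomorphic functions}
Let $1<p<\infty$ and $K\ge10$. Any dependence of constants on $K$ will be shown.
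For $\theta=(i,j,l)\in\Z\times\Z\times\Z^m$, define the lattice point
$$y_\theta=Y\big(t_i,\sqrt{t_i/s_j}\;l,\,s_j\big),\qquad
t_i=e^{i/K^2},\quad s_j=K^{2j}.$$
We call $j$ the level of $\theta$, and write $g_\theta=g_{y_\theta}$ and
$s_\theta=s_j$. The plate $P_\theta$ is the inverse image under $g_\theta^*$ of
$$\{|\log\xi_1|\le K^{-2},\ |a|_\infty\le1,\ |\varrho|\le1\}.$$
Take $\phi\in C_c^\infty(-1,1)$ whose integer translates sum to $1$. Let
$T_\theta$ be the multiplier obtained by composing
$\phi(K^2\log\xi_1)\prod_k\phi(a_k)$ with $g_\theta^*$. Its norm is bounded
independently of $\theta$ and $K$. On each level, $\sum T_\theta$ is the identity
on $\{\xi_1>0\}$.

An \emph{atomic sequence} is a sequence $F=(F_\theta)$ in $L^p(\R^n)$, where
$F_\theta$ has spectrum in $P_\theta$, with finitely many nonzero terms on each
level and none on high levels. We set
$$\|F\|_{l^p_\nu}^p=\sum_\theta\|F_\theta\|_p^p\,\Delta^\nu(y_\theta),\qquad
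SF(z)=\sum_\theta\one_{\{s\le s_\theta\}}F_\theta(z).$$
The second sum is locally finite on $\D$.

\begin{proposition}\label{atomic}
For $u\in C_c^\infty(\D)$ there are a function $R$ and an atomic sequence $F$,
both linear in $u$, such that
$$u\equiv R+SF,\qquad\|R\|_{p,\alpha}+\|F\|_{l^p_\nu}\le C_K\|\db u\|_B .$$
\end{proposition}
\begin{proof}
Put $U(\xi,y)=e^{(\xi|y)}\hat u(\xi,y)$. For a vector field $X$ on $\Omega$,
$e^{-(\xi|y)}XU$ is the Fourier transform of $-2i\sum X_j\partial u/\partial\bar z_j$.
In particular, a function is holomorphic when its $U$ is independent of $y$.

\emph{Step 1: projection on the fibres.} Let $\psi=\psi(\xi_1,a)$ be smooth,
supported in $\{1\le\xi_1\le2,\ |a|\le1\}$, with $\int\psi\,da\,d\xi_1/\xi_1=1$.
Then $\int\psi(g_w^*\xi)\,d\mu_s(w)=1$ for $\xi_1>0$, where $w$ runs over the
level $s_w=s$. Define
$$V(\xi,s)=\int\psi(g_w^*\xi)U(\xi,w)\,d\mu_s(w),\qquad
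\widehat{\Pi u}(\xi,y)=e^{-(\xi|y)}V(\xi,s).$$
The multiplier $\psi(g_w^*\xi)e^{-(\xi|y-w)}$ does not involve $\xi_n$, and by
(M2) its norm is $O(\kappa(g_w^{-1}y))$. So $\Pi$ acts on each fibre, and it is
bounded on $L^p(\D_s,t^\alpha dV)$ by Lemma \ref{schur}. It fixes the holomorphic
functions of this space, by the Paley--Wiener theorem if $p=2$ and by density in
general. Lemma \ref{fibre}, integrated in $z_n$, gives
$$\|u-\Pi u\|_{p,\alpha}\lesssim\|\db u\|_B .$$

In the integral defining $V$, substitute $v_w=a(\xi)-\sqrt{t_w/s}\;b$ and
differentiate in $s$ with $b$ fixed. We get
$s\partial_sV=\int e^{(\xi|w)}\widehat\Gamma_w\,d\mu_s(w)$, where
$$\widehat\Gamma_y(\xi)=\psi(g_y^*\xi)e^{-(\xi|y)}
\Big(s\partial_sU+\tfrac12\,a(g_y^*\xi)\cdot\sqrt{t/s}\,\nabla_vU\Big).$$
Only invariant fields occur here, and $V$ vanishes for small $s$. Hence
\begin{equation}\label{V}
V(\xi,s)=\int\one_{\{s>s_w\}}e^{(\xi|w)}\widehat\Gamma_w\,d\mu(w),\qquad
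\int\|\Gamma_w\|_p^p\,\Delta^\nu d\mu\lesssim\|\db u\|_B^p .
\end{equation}
Moreover, $\Gamma_w=0$ for $w$ outside a compact set.

\emph{Step 2: removing the frequencies far from $\partial\Omega$.} Let
$\chi(\xi_n)$ be smooth, equal to $1$ for $\xi_n\le3$ and to $0$ for $\xi_n\ge4$.
Let $\vartheta\in C_c^\infty(-\frac12,\frac12)$ equal $1$ on
$[-\frac14,\frac14]$, and put $\beta(r,\xi_n)=\vartheta(r)\vartheta(r\xi_n)$. Then
\begin{equation}\label{split}
\one_{\{s>1\}}=\chi+\mathcal A_s+\int_0^{1/2}\one_{\{s\le r\}}\,b_r\,\frac{dr}r,
\end{equation}
where $\mathcal A_s=\one_{\{s>1\}}-\chi\,(1-\beta(s,\cdot))$ and
$b_r=\chi\,r\partial_r\beta$.

The $L^p$ norm of a multiplier in one variable is controlled by its supremum plus
its variation. For $s>1$, $\mathcal A_s$ is supported in $\{\xi_n\ge3\}$. For
$s<\frac1{16}$, both $\mathcal A_s$ and $b_s$ are supported in
$\{\xi_n\le-1/(4s)\}$. So $\mathcal A_se^{-\xi_n(s-1)}$ has norm
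$O(e^{-3s-c/s})$, and $b_re^{\xi_n}$ has norm $O(e^{-c/r})$.

Insert \eqref{split} in \eqref{V}, with $s/s_w$ and $g_w^*\xi$ in place of $s$
and $\xi$. The first term is independent of $y$. By (M2), the second contributes
to $\Pi u$ a function $u_1$ with
$$\|u_1(\cdot+iy)\|_p\lesssim\int\kappa(g_w^{-1}y)\|\Gamma_w\|_p\,d\mu(w).$$
Thus $\|u_1\|_{p,\alpha}\lesssim\|\db u\|_B$.

In the third term, take $Y(t_w,v_w,rs_w)$ as the new variable $w$, and integrate
in $r$. This changes $\mu$ and $\Delta$ by powers of $r$, which are absorbed by
$e^{-c/r}$. We arrive at
$$\Pi u\equiv u_1+\int\one_{\{s\le s_w\}}F_w(z)\,d\mu(w),\qquad
\int\|F_w\|_p^p\,\Delta^\nu d\mu\lesssim\|\db u\|_B^p .$$
Here $g_w^*$ maps the spectrum of $F_w$ into
$\{1\le\xi_1\le2,\ |a|\le1,\ |\varrho|\le2\}$. Also $F_w=0$ unless $(t_w,v_w)$ is
in a compact set and $s_w$ is bounded above.

\emph{Step 3: discretization.} Define $j(w)$ by $2s_{j(w)}\le s_w<2s_{j(w)+1}$.
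For $\theta$ of level $j$, put
$$F_\theta=\int_{\{j(w)=j\}}T_\theta F_w\,d\mu(w).$$
This is an atomic sequence. The integrand vanishes unless $g_\theta^{-1}w$ lies in
a compact set depending only on $K$, so H\"older's inequality gives
$\|F\|_{l^p_\nu}\le C_K\|\db u\|_B$. What is left over is
$\int\one_{\{s_{j(w)}<s\le s_w\}}F_w\,d\mu(w)$. It satisfies the same bound in
$L^p_\alpha$, by (M1) and Lemma \ref{schur}.
\end{proof}

\begin{lemma}\label{contract}
Suppose that $m(\frac p2-1)<2\nu$ and that $K$ is large enough. For every atomic
sequence $F$ there is $R\equiv SF$ with $\|R\|_{p,\alpha}\le C_K\|F\|_{l^p_\nu}$.
\end{lemma}
\begin{proof}
It suffices to find $R_0$ and an atomic sequence $F'$, whose top level is lower
than that of $F$, such that
\begin{equation}\label{step}
SF\equiv R_0+SF',\qquad\|R_0\|_{p,\alpha}\le C_K\|F\|_{l^p_\nu},\qquad
\|F'\|_{l^p_\nu}\le\tfrac12\|F\|_{l^p_\nu}.
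\end{equation}
Indeed, when we iterate, $\sum R_k$ converges in $L^p_\alpha$, while $SF^{(k)}$
eventually vanishes on each compact set.

Call $\pi=(i,j-1,\lfloor l/K\rfloor)$ the parent of $(i,j,l)$. Fix $\pi$ and
change variables by $g_\pi$, so that $y_\pi=\e$. Its children have
$s_\theta=K^2$ and spectra in the sets
$$\{|\log\xi_1|\le K^{-2},\ |a-b|_\infty\le K^{-1},\ |\varrho|\le K^{-2}\},$$
where the points $b\in[0,1)^m$ are $K^{-1}$-separated. In the variables
$(\xi',\xi_n)$ they form a $(K^{-1},C)$-family, with the extra frequency
$|\xi_1-1|\le2K^{-2}$. By Corollary \ref{lp}, their sum is $G_\pi+H_\pi$, where
\begin{equation}\label{merge}
\|G_\pi\|_p^p\lesssim K^{m(\frac p2-1)_++\eps}\sum_{\theta\to\pi}\|F_\theta\|_p^p .
\end{equation}
Both functions have spectrum in $\{|\xi_1-1|\le4K^{-2}\}$. After applying a fixed
smooth multiplier, their spectra also lie in $\{|a|_\infty\le2,\ |\varrho|\le1\}$.
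On the spectrum of $H_\pi$ we have $\xi_n-|\xi'|^2\ge DK^{-2}$. Hence
$\varrho\ge K^{-2}$ there, for a large $D$ independent of $K$.

Put $R_\pi=\one_{\{1<s\le K^2\}}G_\pi-\one_{\{s>K^2\}}H_\pi$. Then
$$\one_{\{s\le K^2\}}\sum_{\theta\to\pi}F_\theta=R_\pi+\one_{\{s\le1\}}G_\pi+H_\pi .$$
Since $H_\pi$ has spectrum in a compact subset of $\Omega$, (M1) gives
$$\|R_\pi(\cdot+iy)\|_p\le C_K\,\kappa(y)
\Big(\sum_{\theta\to\pi}\|F_\theta\|_p^p\Big)^{1/p},$$
with a constant $c$ in $\kappa$ that depends on $K$.

Return to the original variables. By Lemma \ref{schur}, $R_0=\sum R_\pi$
satisfies the bound in \eqref{step}. It follows that $\sum H_\pi$ converges in
$L^p_{\rm loc}$, so its sum is holomorphic.

Finally let $F'_\theta=\sum_\pi T_\theta G_\pi$, where $\pi$ runs over the level
of $\theta$. This is an atomic sequence, and
$SF'=\sum\one_{\{s\le s_\pi\}}G_\pi$. Each $\pi$ contributes to boundedly many
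$\theta$ and conversely, and $\Delta(y_\theta)\simeq\Delta(y_\pi)$ for these
pairs, all uniformly in $K$. Passing from a child to its parent divides $\Delta$
by $K^2$. So \eqref{merge} gives
$$\|F'\|_{l^p_\nu}^p\le CK^{m(\frac p2-1)_++\eps-2\nu}\|F\|_{l^p_\nu}^p,$$
with $C$ independent of $K$. Choose $\eps$ small and then $K$ large.
\end{proof}

\subsection{Solvability in $L^p$}

\begin{theorem}\label{main}
Let $n\ge3$, $\alpha\ge0$ and $1<p\le\infty$. These conditions are equivalent.
\begin{itemize}
\item[(i)] $p<4+\frac{4\alpha+4}{n-2}$.
\item[(ii)] Every $\db$-closed $(0,1)$-form $f$ on $\D$ (or on $\LL$) with
$\|f\|_B<\infty$ equals $\db u$ for some $u$ with
$\|u\|_{p,\alpha}\lesssim\|f\|_B$.
\item[(iii)] Every $\db$-closed $(0,1)$-form with coefficients in
$L^p_\alpha(\LL)$ equals $\db u$ for some $u\in L^p_\alpha(\LL)$.
\end{itemize}
\end{theorem}
\begin{proof}
(i)$\Rightarrow$(ii). Since $2\nu=2\alpha+m+2$, condition (i) is the hypothesis
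of Lemma \ref{contract}. That lemma and Proposition \ref{atomic} give (ii) for
$f\in\db C_c^\infty$. By Lemma \ref{dense}, a general $f$ is a sum $\sum f_k$ of
such forms with $\sum\|f_k\|_B\le2\|f\|_B$. Add the solutions.

(ii)$\Rightarrow$(iii). On the bounded domain $\LL$ we have $|f|_B\lesssim|f|$.

(iii)$\Rightarrow$(i). We first pass to periodic data. Let $\|\cdot\|_\#$ be the
$L^p$ norm on $(\R/2\pi\Z)^n\times\Omega$ with weight $\Delta^\alpha$. As in
(R4), choose an entire function $\eta$ such that
$$\sum_{\omega\in2\pi\Z^n}\eta(z-\omega)^2=1,\qquad
|\eta(x+iy)|\le C_M(1+|x|)^{-M}e^{|y|}\ \text{ for all }M.$$
Let $f$ be a closed periodic form on $\D$ with $\|e^{2|y|}f\|_\#<\infty$. By
(iii), the open mapping theorem and the Cayley transform, there is $u_0$ with
$\db u_0=\eta f$ and $\|u_0\|_{p,\alpha}\lesssim\|(1+|z|)^2\eta f\|_{p,\alpha}$.
Then $u=\sum_\omega(\eta u_0)(\cdot-\omega)$ is periodic, and
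\begin{equation}\label{per}
\db u=f,\qquad\|e^{-|y|}u\|_\#\lesssim\|e^{2|y|}f\|_\# .
\end{equation}

Let $\lambda\ge2$ and $N$ be large integers. For $k\in\Z^m$ with $|k|\le N$, put
$\xi^k=(N^2,Nk,|k|^2-\lambda)$ and $e_k(z)=e^{i(\xi^k|z)}$. By \eqref{pair},
$$|e_k|=\exp(-N^2t-s|Nv-k|^2+\lambda s).$$
Let $\chi$ now be a smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on
$[2,\infty)$. For a set $\Lambda$ of indices, let
$$f_\Lambda=\db\Big(\chi(\lambda s)\sum_{k\in\Lambda}e_k\Big).$$
On its support we have $s\simeq1/\lambda$, and
$e^{2|y|}|e_k|\lesssim\exp(-\frac12N^2t-\frac12s|Nv-k|^2)$ for large $N$.
Estimating the sum in $L^1(dv)$ and in $L^\infty(dv)$, we get
\begin{equation}\label{data}
\|e^{2|y|}f_\Lambda\|_\#\lesssim
\lambda^{1+m/2}\big(N^{-2\alpha-2-m}\,\#\Lambda\big)^{1/p}.
\end{equation}

Let $u$ satisfy \eqref{per} with $f=f_\Lambda$. The difference between $u$ and
$\chi(\lambda s)\sum e_k$ is holomorphic. So the component of $u$ of frequency
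$\xi^k$, $k\in\Lambda$, is $(\chi(\lambda s)-c_k)e_k$ for a constant $c_k$. The
regions
$$\{t\le N^{-2},\ |Nv-k|<\tfrac12,\ 1\le s\le2\}$$
are disjoint and uniformly bounded, with $\Delta^\alpha dy$-measure
$\simeq N^{-2\alpha-2-m}$. On the $k$-th one,
$\|u(\cdot+iy)\|_p\gtrsim|c_k|e^\lambda$. Hence
$$\|(c_k)\|_{l^p(\Lambda)}\le Ce^{-\lambda}\lambda^{1+m/2}(\#\Lambda)^{1/p}.$$
We fix $\lambda$, independently of $N$ and $\Lambda$, so that
\begin{equation}\label{ck}
\|(c_k)\|_{l^p(\Lambda)}\le\tfrac14(\#\Lambda)^{1/p}.
\end{equation}

Take $\Lambda=\{|k|\le N\}$. Then $|c_k|\le\frac12$ for at least half of the
indices. For $t\le N^{-2}\le s\le1/\lambda$, Bessel's inequality gives
$$\int_{|v|\le2}\|u(\cdot+iy)\|_2^2\,dv\gtrsim
\sum_{|c_k|\le1/2}\int_{|v|\le2}e^{-2s|Nv-k|^2}dv\gtrsim s^{-m/2}.$$
For $p=\infty$ this contradicts \eqref{per} and \eqref{data} as $N\to\infty$.
For $2\le p<\infty$, the same estimates and H\"older's inequality give
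$$\int_{N^{-2}}^{1/\lambda}s^{\alpha+m-mp/4}\,ds\le C_\lambda
\quad\text{for all large }N.$$
So $mp/4<\alpha+m+1$, which is (i). For $p<2$ there is nothing to prove.
\end{proof}

\subsection{Linear solution operators}

\begin{theorem}\label{linear}
Let $n\ge3$, $\alpha\ge0$ and $1<p\le\infty$. The solution in {\rm(ii)}, or in
{\rm(iii)}, of Theorem \ref{main} can be given by a bounded linear operator if
and only if $p<3+\frac{2\alpha+4}{n-2}$.
\end{theorem}
\begin{proof}
For sufficiency, take $H_\pi=0$ in the proof of Lemma \ref{contract}, which then
becomes linear. For $p\le2$, \eqref{merge} is unchanged. For $p>2$, Theorem
\ref{BD}, with H\"older's inequality and Fubini's theorem, gives \eqref{merge}
with the exponent
$$\max\big(m(\tfrac p2-1),\ mp-2m-2\big)+\eps .$$
Under our hypothesis this is less than $2\nu$ for small $\eps$. We obtain a
bounded linear solution operator on $\db C_c^\infty$, and it extends by Lemma
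\ref{dense}.

For necessity it is enough to consider (iii), and $p<\infty$ by Theorem
\ref{main}. The solution in \eqref{per} now depends linearly on $f$. Averaging
over translations in $x$, we may assume that, on the span of the forms
$f_{\{k\}}$, it commutes with them. The solution for $f_\Lambda$ is then
$$u=\sum_{k\in\Lambda}(\chi(\lambda s)-c_k)e_k,$$
with $c_k$ independent of $\Lambda$. By \eqref{ck} for singletons,
$|c_k|\le\frac14$ for every $k$.

Take $\Lambda=\{|k|\le N\}$, $t\le N^{-2}\le s\le1/\lambda$ and $|v|\le\frac12$.
Let $k_0\in\Z^m$ be nearest to $Nv$. We have
$$(\xi^k|x)=(\xi^{k_0}|x)+(k-k_0)\cdot(2Nx'+2k_0x_n)+|k-k_0|^2x_n .$$
Consider the points of the torus where $|x_n|\le\eps s$ and $2Nx'+2k_0x_n$ is
within $\eps s^{1/2}$ of $2\pi\Z^m$. At these points
$$|u|\gtrsim\sum_{|k|\le N}e^{-s|Nv-k|^2}
\Big(\tfrac34-C\eps\big(1+s|k-k_0|^2\big)\Big)\gtrsim s^{-m/2}$$
for a small fixed $\eps$. They form a set of measure $\simeq s^{m/2+1}$. So
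\eqref{per} and \eqref{data} imply
$$\int_{N^{-2}}^{1/\lambda}s^{\alpha+m+\frac m2+1-\frac{mp}2}\,ds\le C_\lambda
\quad\text{for all large }N.$$
This forces $p<3+(2\alpha+4)/m$.
\end{proof}

\end{document}
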